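\documentclass{amsart}

\usepackage{amssymb,mathrsfs,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{thm: main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Isom}{\mathrm{Isom}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Closing Flats in Smooth Four-Manifolds of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed smooth four-manifold of nonpositive curvature whose universal cover contains a flat plane. We show that $M$ contains an immersed flat torus, unless it contains a piece of totally geodesic hypersurface which is locally the product of a line and a hyperbolic plane. With no exception, $M$ contains a flat torus as soon as a closed geodesic bounds a flat half-plane.
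\end{abstract}

\maketitle

\section{Introduction}

A \textit{$k$-flat} in a Riemannian manifold is a subset which is isometric, in the induced distance, to $\R^k$. Let $M$ be a closed manifold of nonpositive sectional curvature, with universal cover $X$ and fundamental group $\Gamma$. The group $\Gamma$ is word hyperbolic exactly when $X$ has no $2$-flat \cite{Eberlein, BH}. By the flat torus theorem, a subgroup $\Z^k<\Gamma$ acts cocompactly on some $k$-flat, which then covers an immersed totally geodesic flat torus in $M$ \cite{GW, LY}.

The \textit{flat closing problem} asks for the converse: if $X$ contains a $2$-flat, must $\Gamma$ contain $\Z^2$? The question is attributed to Eberlein (see \cite{BM, CLMT}). The answer is yes in dimension three, and more generally when $X$ has a flat of codimension one, by work of Buyalo and Schroeder \cite{Buyalo, Schroeder}. It is yes for real analytic metrics, as Schroeder showed in dimension four \cite{Schroeder4} and Bangert--Schroeder in every dimension \cite{BS}. Constantine--Lafont--McReynolds--Thompson treat flats which have a tubular neighborhood of zero curvature \cite{CLMT}. For singular $\mathrm{CAT}(0)$ spaces the answer is no, by an example of Martelli \cite{Martelli}.

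The first case left by these results is that of a $2$-flat in a smooth four-manifold. Here the analytic arguments break down at the start. For an analytic metric, the lines parallel to a given line fill a complete submanifold, and the set of flats is an analytic set. For a smooth metric the parallel lines might fill only the product of a line with an ideal triangle, and flats can come in Cantor families, as they do in graph manifolds. We prove the following.

\begin{maintheorem}
Let $M$ be a closed $C^\infty$ Riemannian four-manifold of nonpositive sectional curvature with universal cover $X$. Suppose that $\pi_1(M)$ does not contain $\Z^2$.
\begin{enumerate}
\item No complete totally geodesic hypersurface of $X$ splits off a line.
\item No lift of a closed geodesic of $M$ bounds a flat half-plane.
\item If $X$ contains a $2$-flat, then it contains a totally geodesic hypersurface isometric to $\R\times U$, where $U$ is an open subset of a plane of constant negative curvature.
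\end{enumerate}
\end{maintheorem}

Part (3) answers the flat closing problem for every smooth four-manifold without such a hypersurface, and in particular whenever no piece of a totally geodesic surface has constant negative curvature. It does not settle the problem for the remaining metrics, which we discuss in Section \ref{section: question}. Part (1) recovers Schroeder's theorem on analytic four-manifolds. Part (2) says that every nontrivial element of $\Gamma$ has rank one. It is not formal, because the holonomy of a closed geodesic may turn the half-plane through an irrational angle (compare the twisted cylinders of \cite{CLMT}).

\subsection{Outline of the proof of the main theorem}

We assume that $\Gamma$ has no $\Z^2$, and we trade the flats, which have codimension two, for convex hypersurfaces $\R\times T$ that we call \textit{walls}.

\begin{enumerate}
\item A flat that does not close up must branch in the limit, so \textbf{$X$ contains a wall} (Proposition \ref{prop: wall exists}). A closed geodesic bounding a half-plane gives a complete wall (Lemma \ref{lemma: no complete}).
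\item Unless $T$ has constant negative curvature on an open set, recurrence shows that \textbf{the Killing fields of $T$ fix a point $y$ at infinity} (Proposition \ref{prop: Killing}). In a minimal family of walls, the point $y$ cannot be locally constant (Proposition \ref{prop: not constant}).
\item Nearby walls which cross have the same point $y$. Hence \textbf{nearby walls do not cross}, and the family is a lamination near its base points (Corollary \ref{cor: no crossing}).
\item A packing argument shows that nearby adjacent leaves are asymptotic, and we prove that \textbf{such leaves have the same point $y$} (Proposition \ref{prop: gap}). Summing along a transversal makes $y$ locally constant after all (Proposition \ref{prop: no family}).
\end{enumerate}

The packing argument in the last step is Schroeder's \cite{Schroeder}. We treat boundary leaves first and the rest of the lamination afterwards, as Bobb does for simplices in divisible convex domains \cite{Bobb}. In those settings asymptotic leaves are an immediate contradiction. Here they are not, and most of Section \ref{section: lamination} is spent on them.

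\section{Background}

\subsection{Convexity}

Let $X$ be the universal cover of a closed manifold of nonpositive curvature. We use the following standard facts \cite{BGS, BH}.

A closed convex set $C\subset X$ is a manifold with boundary. Its interior $C^\circ$ is totally geodesic, and a ray in $C$ which starts in $C^\circ$ stays there \cite{CG}. We write $C(\infty)\subset X(\infty)$ for its ideal boundary. The function $d(\cdot,C)$ is convex.

A \textit{line} is a complete unit speed geodesic. The lines parallel to a line $\ell$ fill a closed convex set which splits as $\R\times Q(\ell)$. We call $Q(\ell)$ the \textit{cross-section}, and identify it with the slice through $\ell(0)$. Likewise the complete totally geodesic planes parallel to a given one, $T$, fill a closed convex set $S\times T$. Two such planes with the same ideal boundary are parallel.

For $\xi\in X(\infty)$, let $b_\xi$ be a Busemann function and $u_\xi=-\nabla b_\xi$. The field $u_\xi$ is $C^1$, and $\nabla u_\xi$ is bounded uniformly in $\xi$. A Jacobi field $J$ along a ray to $\xi$ is bounded if and only if $J'=\nabla_Ju_\xi$ \cite{HI}. Along any ray $\rho$,
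\begin{equation}\label{eq: angle}
t\mapsto\angle_{\rho(t)}(\rho(\infty),\xi)\quad\text{is nondecreasing.}
\end{equation}

\subsection{Two closing theorems}

\begin{theorem}[\cite{Schroeder}]\label{thm: Schroeder}
If the universal cover of a closed nonpositively curved $n$-manifold contains an $(n-1)$-flat, then its fundamental group contains $\Z^{n-1}$.
\end{theorem}

\begin{theorem}[\cite{BBS}]\label{thm: BBS}
The fundamental group of a closed nonpositively curved manifold of rank $k$ contains $\Z^k$. In particular it contains $\Z^2$ if the universal cover is a nontrivial Riemannian product.
\end{theorem}

\subsection{Standing notation}

\textbf{From here until Section \ref{section: main}}, $M=\Gamma\backslash X$ is a closed smooth four-manifold of nonpositive curvature, and \textbf{$\Gamma$ does not contain $\Z^2$}. Passing to a double cover, we assume that $M$ is oriented. Let $s_0>0$ be the length of its shortest closed geodesic. In estimates, $C$ denotes a positive constant which may change from line to line.

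Consider a sequence of pointed closed convex subsets of $X$, or of isometric embeddings into $X$ of a fixed pointed proper space. After moving each term by an element of $\Gamma$, a subsequence converges on compact sets. We call the result a \textit{limit}. A limit of cross-sections lies in the cross-section of the limit line.

When a group $G$ acts on such objects by reparametrization, a nonempty closed $\Gamma\times G$-invariant set is \textit{minimal} if it contains no smaller one. Every nonempty closed invariant set contains a minimal one, and the points of minimal sets are \textit{uniformly recurrent}. If $G=\R^k$, such a point returns modulo $\Gamma$ to each of its neighborhoods along a set of times which meets every ball of some fixed radius.

\subsection{Consequences of having no $\Z^2$}

\begin{lemma}\label{lemma: fixed}
If $\gamma\in\Gamma\setminus\{1\}$ fixes $\xi\in X(\infty)$, then $\xi$ is an endpoint of the axes of $\gamma$, and $|b_\xi\circ\gamma-b_\xi|\geq s_0$. The stabilizer of $\xi$ is cyclic.
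\end{lemma}

\begin{proof}
Let $\R\times Y$ be the union of the axes of $\gamma$. The displacement of $\gamma$ is convex and bounded on rays to $\xi$, so a ray from $\R\times Y$ to $\xi$ stays in $\R\times Y$. If $\xi$ is not an endpoint of the axes, then $Y$ is unbounded. The centralizer $Z(\gamma)$ acts cocompactly on $\R\times Y$ \cite{Ruane}, so $Z(\gamma)/\langle\gamma\rangle$ is an infinite group acting properly and cocompactly on the $\mathrm{CAT}(0)$ space $Y$. Such a group has an element of infinite order \cite{Swenson}, which gives $\Z^2<\Gamma$.

So $\xi$ is an endpoint, and $\gamma$ shifts $b_\xi$ by its translation length. The shift therefore embeds the stabilizer of $\xi$ as a discrete subgroup of $\R$.
\end{proof}

\begin{lemma}\label{lemma: visibility}
No cross-section contains a flat sector of positive angle, and the distance between parallel $2$-flats is at most some constant $D_0$. If $C$ is a closed convex subset of a cross-section, then any two points of $C(\infty)$ are joined by a line in $C$.
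\end{lemma}

\begin{proof}
If either of the first two claims failed, a limit would give a $3$-flat, contrary to Theorem \ref{thm: Schroeder}. If the last claim fails, then $C(\infty)$ contains a nontrivial Tits segment \cite[II.9.21]{BH}, and hence two points $\xi,\xi'$ at angle $\alpha\in(0,\pi)$. Along a ray $\rho\subset C$ to $\xi$, the angle $\angle_{\rho(t)}(\xi,\xi')$ tends to $\alpha$ \cite[II.9.8]{BH}. A limit with base points $\rho(t)$, $t\to\infty$, contains a line along which some ideal point is seen at the constant angle $\alpha$. It therefore contains a flat sector \cite[II.9.9]{BH}, a contradiction.
\end{proof}

\section{Cores, walls, and their Killing fields}

\subsection{Cores}

The next definition follows Leeb \cite{Leeb}.

\begin{definition}
Let $C$ be a closed convex subset of a cross-section, with at least three ideal points. A \emph{core} of $C$ is a minimal closed convex subset of $C$ with ideal boundary $C(\infty)$. A \emph{wall} is a convex set $\R\times T\subset X$, where $T$ is two-dimensional and is its own core. The wall is \emph{complete} if $T$ is a complete surface without boundary.
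\end{definition}

Every complete totally geodesic hypersurface which splits off a line is a complete wall.

\begin{lemma}\label{lemma: cores}
Cores exist and have dimension $2$ or $3$. Two cores of $C$ which meet are equal. Every Lipschitz affine function on a core is constant. A two-dimensional core has negative curvature at some interior point.
\end{lemma}

\begin{proof}
Fix a line in $C$. By Lemma \ref{lemma: visibility}, each closed convex subset with ideal boundary $C(\infty)$ contains a parallel line at distance at most $D_0$, and so meets a fixed compact set. A nonempty intersection of such subsets has the same ideal boundary. This gives existence, by Zorn's lemma, and the second claim. A set with three ideal points has dimension at least $2$.

A Lipschitz affine function has a slope at each ideal point. Any two ideal points of a core are joined by a line, so their slopes are opposite. As there are three such points, all slopes vanish. A level set then has the full ideal boundary, so it is the whole core. Finally, a flat two-dimensional core would contain a flat sector.
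\end{proof}

\begin{lemma}\label{lemma: thick}
Suppose that lines $\ell_n$ converge to $\ell$, and that $Q(\ell_n)$ converges to a set with a three-dimensional core $T$. Then $\ell_n$ is parallel to $\ell$ for all large $n$.
\end{lemma}

\begin{proof}
The set $\R\times T^\circ$ is open in $X$. By convexity, each of its compact subsets lies in the interior of $\R\times Q(\ell_n)$ for large $n$. There the unit fields $V_n$ and $V$ tangent to the two families of lines are both parallel, and $V_n\to V$. If $V_n\neq V$ for infinitely many $n$, then $(V_n-V)/|V_n-V|$ subconverges to a parallel unit field orthogonal to $V$. This is the gradient of a nonconstant affine function on $T$, contrary to Lemma \ref{lemma: cores}.
\end{proof}

\subsection{Periodic lines}

Call a line \textit{periodic} if it is parallel to an axis of a nontrivial element of $\Gamma$.

\begin{lemma}\label{lemma: thick periodic}
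If $Q(\ell)$ has a three-dimensional core, then $\ell$ is periodic.
\end{lemma}

\begin{proof}
Choose $x_n\to\infty$ and distinct $\gamma_n\in\Gamma$ so that the lines $\gamma_n\ell(\cdot+x_n)$ and their cross-sections converge. The limit set is isometric to $Q(\ell)$. By Lemma \ref{lemma: thick}, $\gamma_m^{-1}\gamma_n$ fixes both endpoints of $\ell$ for large $m\neq n$. Now apply Lemma \ref{lemma: fixed}.
\end{proof}

\begin{lemma}\label{lemma: rotation}
Let $\ell$ be parallel to an axis of $\gamma$, with $Q=Q(\ell)$ unbounded. After replacing $\gamma$ by a power, the isometry of $Q$ induced by $\gamma$ generates a dense subgroup of a circle $\Theta<\Isom(Q)$ which fixes no point of $Q(\infty)$. If $T\subset Q$ is a complete totally geodesic plane, then $\Theta$ preserves $T$, and $T(\infty)$ is a $\Theta$-orbit.
\end{lemma}

\begin{proof}
The induced isometry fixes the point $q\in Q$ given by the axis. It preserves angles at $q$, so it comes from an orthogonal map of the three-dimensional normal space of the axis. By Lemma \ref{lemma: fixed}, none of its nontrivial powers fixes a point of $Q(\infty)$. So some power is an irrational rotation, which proves the first claim.

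View $Q(\infty)$ as a subset of the unit sphere $S^2$ of that normal space. If the circle $T(\infty)$ is not an orbit, then $\Theta\cdot T(\infty)$ has interior in $S^2$. In that case $\R\times Q$ contains arbitrarily large balls of $X$, and a limit shows that $X$ splits off a line, contrary to Theorem \ref{thm: BBS}. So $T(\infty)$ is an orbit, and $\Theta$ preserves the union $T\times I$ of the planes in $Q$ parallel to $T$. Here $I$ is an interval, on which the circle $\Theta$ acts trivially.
\end{proof}

\begin{lemma}\label{lemma: no complete}
Suppose that $X$ contains no complete wall. Then periodic lines have bounded cross-sections, every core of a cross-section is two-dimensional, and $\Isom(T)$ is discrete for every wall $\R\times T$.
\end{lemma}

\begin{proof}
If $\R\times T$ is a wall, then $T(\infty)$ contains no nondegenerate continuum. Otherwise the rays to it from an interior point would fill a sector of $T$. This sector contains arbitrarily large discs, and a limit would be a complete wall.

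Suppose that $\ell$ is periodic and $Q(\ell)$ contains a ray $\rho$. By Lemma \ref{lemma: rotation}, $\Theta\cdot\rho(\infty)$ is a nondegenerate continuum, and by \eqref{eq: angle} its visual diameter from $\rho(t)$ is bounded below. Choose $t_n\to\infty$ and $\gamma_n$ so that the pointed sets $\gamma_n(Q(\ell),\rho(t_n))$ converge, together with the lines through their base points. The limit has a nondegenerate continuum at infinity, so its cores are three-dimensional. By Lemma \ref{lemma: thick}, for large $m,n$ the element $\gamma_m^{-1}\gamma_n$ lies in the stabilizer of $\ell(\infty)$. This group is cyclic, so it preserves a line parallel to $\ell$, and the distance to that line. But $\gamma_m^{-1}\gamma_n$ takes $\rho(t_n)$ close to $\rho(t_m)$, which is absurd for $m\gg n$. This proves the first claim, and the second follows from Lemma \ref{lemma: thick periodic}.

By the first paragraph, a one-parameter subgroup of $\Isom(T)$ fixes $T(\infty)$ pointwise. Choose three ideal points. For each pair, the lines joining them fill an invariant strip of width at most $D_0$. The sum of the distances to the three strips is an invariant proper function, so the group fixes a point of $T$. It also fixes three rays from this point, and so it is trivial.
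\end{proof}

\subsection{Branching of flats}

The first half of the next proof is the large disc argument of Hruska and Kleiner \cite{HK}; see also \cite[Lemma 4.3]{Zero}.

\begin{proposition}\label{prop: wall exists}
Suppose that $X$ contains a $2$-flat and no complete wall. Then there are a uniformly recurrent line $\ell$, a two-dimensional core $T$ of $Q(\ell)$, a line $\beta\subset T$, and a unit normal field $\mathbf n$ of the flat $\R\times\beta$ tangent to $\R\times T$, such that
\begin{enumerate}[label=(\roman*)]
\item $T$ has points on the side $\mathbf n$ of $\beta$, but no line parallel to $\beta$ on that side;
\item the pair $(\R\times\beta,\mathbf n)$ is uniformly recurrent under translations of $\R^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\FF$ be a minimal set of isometric embeddings $\R^2\to X$, for the action of translations, and let $F\in\FF$. Suppose that all elements of $\FF$ near $F$ have image parallel to that of $F$. The flats parallel to $F$ fill the product of $\R^2$ with a compact convex set. By uniform recurrence the stabilizer of this product acts cocompactly on it, hence on the flat through the circumcenter, and Bieberbach's theorem gives $\Z^2<\Gamma$. So there are $F_n\to F$ for which the convex functions $\phi_n=d(F(\cdot),F_n(\R^2))$ are unbounded.

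Fix $D>D_0$. The largest disc about $0$ in the convex set $\{\phi_n\leq D\}$ has radius tending to infinity. Take a limit with base point where this disc touches the boundary of the set. After a fixed rotation of coordinates we obtain a new $F\in\FF$ and a flat $F'$ such that $d(F(x,t),F')$ is at most $D$ for $t\leq0$ and at least $D$ for $t\geq0$. The line $\ell=F(\cdot,0)$ is at constant distance $D$ from $F'$, so $F'$ is a union of lines parallel to $\ell$. Since $D>D_0$, the two flats are not parallel. Thus $Q(\ell)$ has at least three ideal points. This persists in limits of translates of $F$ along $\ell$, so we may assume that $\ell$ is uniformly recurrent.

Let $T$ be a core of $Q(\ell)$. It is two-dimensional by Lemma \ref{lemma: no complete}. Its lines parallel to $F(0,\cdot)$ fill a nonempty strip, possibly of width zero, which is not all of $T$. Let $\beta$ be an edge of the strip beyond which $T$ continues, and let $\mathbf n$ point away from the strip. This gives (i).

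For (ii), consider the triples consisting of an element of $\FF$, a parametrized flat within a fixed distance of it, and a parallel unit normal field along the latter. Modulo $\Gamma$ they form a compact extension of $\FF$. In an extension of a minimal system, each point is proximal to a uniformly recurrent point of the same fiber \cite{Auslander}. Here distinct points of a fiber are never proximal: either their flats stay a constant positive distance apart, or their normal fields make a constant positive angle. So every triple is uniformly recurrent.
\end{proof}

\subsection{Killing fields}

Let $\R\times T$ be a wall and $K$ the curvature of $T$. We say that $y\in T(\infty)$ is \textit{invariant} if every Killing field of $T^\circ$ commutes with $u_y$. These Killing fields need not be complete.

\begin{proposition}\label{prop: Killing}
Let $T$ be as in Proposition \ref{prop: wall exists}. Either $K$ is a negative constant on some open subset of $T^\circ$, or $T$ has an invariant ideal point.
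\end{proposition}

\begin{proof}
Suppose that there is no such open subset. Two linearly independent Killing fields on a connected surface are pointwise independent on a dense set, and so force $K$ to be constant. By Lemma \ref{lemma: cores} this constant would be negative. Hence we may assume that the Killing fields of $T^\circ$ are the multiples of one field $Z\neq0$.

Use the coordinates $(t,s)\mapsto\exp_{\beta(t)}(s\mathbf n)$, in which the metric is $ds^2+E^2dt^2$, with $E=1$ and $E_s=0$ at $s=0$. The pair $(Z,\nabla Z)$ satisfies a linear differential equation with bounded coefficients along any unit speed curve, so $Z$ extends smoothly to $\beta$. The Killing equations give
\[
Z=a\,\partial_t+\varphi(t)\,\partial_s,\qquad a=a_0-\varphi'(t)\int_0^sE^{-2},\qquad \varphi''=-K(t,0)\varphi,
\]
where $a_0$ is a constant.

Suppose that $\varphi$ is bounded towards an end $y$ of $\beta$. Then $(Z,\nabla Z)$ is bounded on that half of $\beta$, and by the differential equation it is bounded on every ray in $T^\circ$ to $y$. On such a ray $Z$ is a bounded Jacobi field, so $\nabla_{u_y}Z=\nabla_Zu_y$. Thus $y$ is invariant. Since $|\varphi|$ is convex, it remains to rule out that $|\varphi|\to\infty$ at both ends.

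Assume that it does. Differentiating $ZK=0$ in $s$ gives
\begin{equation}\label{eq: jets}
\varphi K_{ss}=\varphi'K_t-a_0K_{ts}\qquad\text{at }s=0.
\end{equation}
The derivatives of $K$ at $(t,0)$ are continuous $\Gamma$-invariant functions of the frame $(\beta'(t),\mathbf n)$, and they do not change along the factor $\R$. By (ii) they recur along a sequence $t_j\to+\infty$, and along a sequence $t_j\to-\infty$. The function $\varphi'/\varphi$ solves $\lambda'+\lambda^2=-K(t,0)$, and for large $|t|$ it is bounded and has the sign of $t$. Divide \eqref{eq: jets} by $\varphi$ and take limits along the two sequences. We obtain solutions $\lambda_+\geq0\geq\lambda_-$ of this Riccati equation on $\R$ with
\[
K_{ss}=\lambda_+K_t=\lambda_-K_t\qquad\text{at }s=0.
\]
If $\lambda_+$ and $\lambda_-$ agree at one point, then both vanish identically and $K(t,0)=0$. Otherwise $K_t(t,0)=0$. In both cases $K$ is constant on $\beta$. Since $Z$ is transverse to $\beta$ for large $|t|$, the curvature has this same value on an open set. So $K=0$ on $\beta$, and $\varphi$ is affine.

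Take a ray in $T^\circ$ to $\beta(+\infty)$ on the side $\mathbf n$. It is the graph $s=w(t)$ of a positive nonincreasing function. If $w$ had a positive limit, then by (ii) the line $\beta$ would bound a flat strip in the direction $\mathbf n$. The lines of this strip near $\beta$ meet $T$, and hence lie in $T$, contrary to (i). So $w$ and $w'$ tend to $0$. Under the graph, $a$ is bounded while $|\varphi|\to\infty$. Thus for large $t$ each point under the graph is joined to $\beta$ by an orbit of $Z$ which stays under the graph, and $K=0$ there. But then $w$ is eventually affine, positive, and tends to $0$, which is impossible.
\end{proof}

\subsection{Admissible families}

For a wall $\R\times T$, let $G=\R\times\Isom_0(T)$ be the identity component of its isometry group. It acts by precomposition on isometric embeddings $\iota\colon\R\times T\to X$.

\begin{definition}
A minimal set $\MM$ of such embeddings is \emph{admissible} if it has one of the following types.
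\begin{enumerate}[label=(\Roman*)]
\item $X$ has no complete wall, $T$ has an invariant ideal point $y$, and each $\iota\in\MM$ takes $T$ to a core of the cross-section of its lines.
\item $T$ is complete and has an invariant ideal point $y$.
\item $T$ is complete and has constant negative curvature.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop: family exists}
An admissible family exists if $X$ contains a complete wall. One also exists if $X$ contains a $2$-flat but no totally geodesic hypersurface $\R\times U$ with $U$ of constant negative curvature.
\end{proposition}

\begin{proof}
Let $\R\times T$ be a complete wall. If $T$ has no nonzero Killing field, every ideal point is invariant. If it has two independent ones, it has constant negative curvature. Suppose that its Killing fields are the multiples of $Z\neq0$. The flow of $Z$ has a fixed point in the disc $T\cup T(\infty)$, so if $Z$ has no zero there is an invariant ideal point. If $Z$ has a zero, it has only one. We then replace the wall by a limit with base points tending to infinity in $T$. Normalized by $|Z|+|\nabla Z|=1$ at the base points, $Z$ subconverges to a nonzero Killing field. This field has no zero, since a zero would be nondegenerate and would persist. So the new wall falls under one of the earlier cases. Any minimal set of embeddings now has type (II) or (III).

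For the second claim we may assume that there is no complete wall. Take $\ell$ and $T$ from Proposition \ref{prop: wall exists} and $y$ from Proposition \ref{prop: Killing}. By Lemma \ref{lemma: no complete}, $G=\R$. Let $\MM$ be a minimal set in the orbit closure of the inclusion. Each $\iota\in\MM$ extends to an embedding of $\R\times Q(\ell)$, taking $\ell$ to a line $\ell'$ in the same minimal set of lines. So there are pointed isometric embeddings $Q(\ell)\to Q(\ell')\to Q(\ell)$. A pointed isometric embedding of a proper space into itself is onto. Hence the first map is onto, and takes $T$ to a core.
\end{proof}

The next two sections show that no admissible family exists.

\section{Nearby walls}

Fix an admissible family $\MM$, and set $N=\R\times T^\circ$, with coordinate $x$ on the first factor. Let $\tau_x\in G$ be translation by $x$. Choose $o\in T^\circ$ with $K(o)<0$, and put $e=(0,o)$. Let $B_r$ be the ball of radius $r$ about $e$, where $r$ is so small that $B_{4r}$ is relatively compact in $N$ and has $K<0$. Orienting $N$ gives each $\iota\in\MM$ a unit normal $\nu$, and hence an orthonormal frame at $\iota(e)$, which determines $\iota$. The \textit{distance} between two embeddings is the distance between these frames in the natural metric on the frame bundle.

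Write $\omega_\pm(\iota)$ for the endpoints of the lines $\iota(\cdot,z)$, and set
\[
\Xi(\iota)=\{\iota(y)\}\ \text{ in types (I) and (II)},\qquad \Xi(\iota)=\iota(T(\infty))\ \text{ in type (III)}.
\]
These are $G$-invariant and $\Gamma$-equivariant.

Where $K<0$, the Ricci tensor of $N$ has the two eigenspaces $\R\partial_x$ and $\partial_x^\perp$. This has two consequences. First, by the Codazzi equation, a totally geodesic surface in $B_{4r}$ is either \textit{horizontal} (orthogonal to $\partial_x$) or tangent to $\partial_x$, and in the second case it is flat. Second, a Killing field of $N$ commutes with $\partial_x$ on $B_{4r}$, hence everywhere. So the space $\mathfrak g$ of Killing fields of $N$ is spanned by $\partial_x$ and the Killing fields of $T^\circ$. For small $Y\in\mathfrak g$, the time-one map $\exp Y$ is defined on a large compact part of $N$. It preserves $\partial_x$, it preserves $u_y$ in types (I) and (II), and it lies in $G$ in type (III).

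\subsection{Graphs and their linearization}

If $\iota'$ is close to $\iota$, then over $B_{3r}$ its image is the normal graph of a small function $f$. In Fermi coordinates along $\iota(N)$ the metric is $ds^2+g_s$, with
\[
\tfrac12\partial_sg_s=sA+s^2A_1+O(s^3),\qquad A(v,v)=-\langle R(v,\nu)\nu,v\rangle\geq0 .
\]
The distance to the wall is convex, so $s\,\partial_sg_s\geq0$ for both signs of $s$. Thus $A_1(v,v)=0$ whenever $A(v,v)=0$. A geodesic $(w,s)$ satisfies $s''=\frac12\partial_sg_s(w',w')$ and $\nabla_{w'}w'=O(s^2+|ss'|)$. Since the graph is totally geodesic, we obtain
\begin{equation}\label{eq: graph}
\Hess f=fA+f^2A_1+O\big((|f|+|df|)^3\big).
\end{equation}
In particular $|f''|\leq C(|f|+|f'|)$ along geodesics, so $f$ vanishes near any point where $|df|$ is much larger than $|f|$. That is,
\begin{equation}\label{eq: Harnack}
|df|\leq C|f|\ \text{ on }B_r\qquad\text{if $f$ has no zero on }B_{2r}.
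\end{equation}

\begin{lemma}\label{lemma: linearize}
Let $j_n,j_n'$ be totally geodesic isometric embeddings of open sets exhausting $N$, with both sequences converging to $\iota\in\MM$. There are $Y_n\to0$ in $\mathfrak g$ with the following property. Let $\eta_n$ be the distance between $j_n$ and $j_n'\circ\exp Y_n$. Along a subsequence, either $\eta_n=0$ for all $n$, or
\[
\eta_n^{-1}\exp_{j_n}^{-1}(j_n'\circ\exp Y_n)\longrightarrow\varphi\nu
\]
in $C^1$ on compact sets, where $\varphi$ is a nonzero solution on $N$ of
\begin{equation}\label{eq: linear}
\Hess\varphi=\varphi A.
\end{equation}
\end{lemma}

\begin{proof}
Choose $Y_n$ in a small closed ball of $\mathfrak g$ so as to minimize $\eta_n$. Then $Y_n\to0$. Suppose that $\eta_n>0$. The shortest segment between the two frames is orthogonal to the submanifold of frames of the maps $j_n'\circ\exp Y$. So its direction subconverges to a unit vector orthogonal to the corresponding submanifold for $\iota$.

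Each of our maps is obtained from its frame through the exponential map, and so depends smoothly on the frame. Hence the rescaled displacements converge to a field $Y+\varphi\nu$ along $\iota$, with $Y$ tangent to $N$, whose $1$-jet at $e$ is that unit vector. All the maps induce the same metric, so $Y\in\mathfrak g$. All take geodesics to geodesics, so the field is Jacobi along every geodesic, which gives \eqref{eq: linear}. The $1$-jet of $Y$ is orthogonal to those of $\varphi\nu$ and of $Y+\varphi\nu$, so $Y=0$.
\end{proof}

\subsection{Walls do not cross}

We say that $\iota$ and a nearby $\iota'$ \textit{cross} if $f$ has a zero in $B_{2r}$ at which $\partial_xf\neq0$. This is an open condition.

\begin{lemma}\label{lemma: contact}
There is $\epsilon_*>0$ such that the following holds for $\iota,\iota'\in\MM$ at distance less than $\epsilon_*$. If $f$ has a zero in $B_{2r}$, then either $\iota'\in\iota G$ or the two cross. If they cross, then $\Xi(\iota)=\Xi(\iota')$.
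\end{lemma}

\begin{proof}
Let $W,W'$ be the two walls, $p$ the common point, and $V,V'$ the directions of their lines at $p$. Suppose that $\partial_xf=0$ there, so that $V$ is tangent to $W'$. The symmetric operator $R(\cdot,V)V$ vanishes on $T_pW$ and preserves $T_pW'$. If $V\neq V'$, it has a nonzero eigenvalue on $T_pW'$, because $K<0$. The eigenvector is then orthogonal to $T_pW$, which is impossible for close walls. So $V=V'$, and the slices $T_1\subset W$ and $T_2\subset W'$ through $p$ lie in one cross-section $Q$.

We claim that $T_1=T_2$. In type (I) they are cores which meet. In the other types they are complete planes through $p$, and it suffices to show that $T_1(\infty)=T_2(\infty)$. If $Q$ has a two-dimensional core, then $Q(\infty)$ embeds in a circle and this is clear. Otherwise both sets are $\Theta$-orbits, by Lemmas \ref{lemma: thick periodic} and \ref{lemma: rotation}. The planes share a line, since $\dim Q\leq3$, so the orbits agree. Hence $W=W'$, and $\iota^{-1}\iota'$ is an isometry of $\R\times T$ near the identity. It lies in $G$ if $\epsilon_*$ is small.

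Now suppose that $\iota$ and $\iota'$ cross. Near $p$ their intersection is a totally geodesic surface transverse to $V$, so it is horizontal in $W$. It is not flat, so it is also horizontal in $W'$. The two slices through $p$ are therefore tangent, and share their geodesics from $p$ for as long as these stay in both.

If the last claim fails for every $\epsilon_*$, there are crossing pairs $\iota_n,\iota_n'\to\iota$ with $\Xi(\iota_n)\neq\Xi(\iota_n')$. By the previous paragraph,
\[
\iota_n'(x_n',z)=\iota_n(x_n,g_nz)
\]
for some $x_n,x_n'$ and some isometries $g_n\to\mathrm{id}$ between open sets exhausting $T^\circ$. Apply Lemma \ref{lemma: linearize} to $j_n=\iota\circ(\mathrm{id}\times g_n)$ and $j_n'=\iota$. The displacements are tangent to $\iota(N)$, so $\eta_n=0$ and $\mathrm{id}\times g_n=\exp Y_n$ along a subsequence. This gives $\Xi(\iota_n)=\Xi(\iota_n')$, a contradiction.
\end{proof}

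\begin{proposition}\label{prop: not constant}
The map $\Xi$ is not constant on any nonempty open subset of $\MM$.
\end{proposition}

\begin{proof}
Otherwise $\Xi$ is locally constant everywhere, by minimality. In types (I) and (II), take $\iota$ recurrent under $\tau_x$, so that $\gamma_n\iota\tau_{x_n}\to\iota$ with $x_n\to\infty$. For large $n$, the element $\gamma_n$ is nontrivial and fixes $\iota(y)$. The function $b_{\iota(y)}$ is constant on $\iota(\R\times\{o\})$, so $\gamma_n$ shifts it by an amount tending to $0$. This contradicts Lemma \ref{lemma: fixed}.

In type (III), take $\iota$ recurrent under the translations of $T$ along a line through $o$. A close return gives $\gamma\neq1$ preserving the circle $\Xi(\iota)$. So $\gamma$ acts as $(\gamma_S,\gamma_T)$ on the union $S\times T$ of the planes with that boundary, and $\gamma_S$ moves a point by less than $s_0$. Hence $\gamma_T$ is hyperbolic. By Lemma \ref{lemma: fixed} its axis is parallel to the axes of $\gamma$. Their cross-section contains the $\gamma$-invariant set $S$, which contains a line and has dimension at most $2$. By Lemma \ref{lemma: rotation}, a circle acts on $S$ with no ideal fixed point. It fixes a point of $S$, and the orbit of a ray from that point is a complete plane. So $X=S\times T$, contrary to Theorem \ref{thm: BBS}.
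\end{proof}

\begin{corollary}\label{cor: no crossing}
If $\iota,\iota'\in\MM$ are at distance less than $\epsilon_*$, then either $\iota'\in\iota G$ or $f$ has no zero on $B_{2r}$.
\end{corollary}

\begin{proof}
If $\iota'$ crosses $\iota$, so does every embedding near $\iota'$. By Lemma \ref{lemma: contact}, $\Xi$ is then constant near $\iota'$.
\end{proof}

\section{The lamination by walls}\label{section: lamination}

\subsection{Neighbors}

Put $\epsilon_0=\epsilon_*/3$. If $\iota'$ is within $\epsilon_0$ of $\iota$, call $f(e)$ the \textit{height} of its image over $\iota$. As the height tends to $0$, the distance from $\iota$ to $\iota'G$ tends to $0$ uniformly. Indeed, a limit pair has height $0$, and so differs by an element of $G$. Choose $\epsilon_1>0$ so small that this distance is less than $\epsilon_0/2$ when $|f(e)|\leq\epsilon_1$.

\begin{definition}
A \emph{neighbor} of $\iota$ is the image $W'$ of some $\iota'\in\MM$ within $\epsilon_0$ of $\iota$, with height in $[-\epsilon_1,\epsilon_1]$. Let $\HH(\iota)$ be the compact set of heights of neighbors. A neighbor of height $h\neq0$ is \emph{adjacent} to $\iota$ if $\HH(\iota)$ has no point strictly between $0$ and $h$.
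\end{definition}

We write $\Xi(W')$ and $\omega_\pm(W')$ for $\Xi(\iota')$ and $\omega_\pm(\iota')$. By Corollary \ref{cor: no crossing}, distinct neighbors are disjoint graphs over $B_r$, so they are ordered by height. By Proposition \ref{prop: not constant}, $0$ is never isolated in $\HH(\iota)$.

A neighbor $W'$ of $\iota$ remains a neighbor of $\iota\tau_x$, with a height that we write $f(x)$, at least until $|f(x)|$ reaches $\epsilon_1$. Order and adjacency persist meanwhile. By \eqref{eq: Harnack}, $|f(x)|$ is comparable to the convex function
\[
D(x)=d(\iota(x,o),W'),
\]
and their ratio tends to $1$ as the height tends to $0$. Note also that by \eqref{eq: angle},
\begin{equation}\label{eq: same end}
\omega_+(W')=\omega_+(\iota)\qquad\text{if }f(x)\to0\text{ as }x\to+\infty,
\end{equation}
and likewise for $\omega_-$.

In type (III), the next proof compares a leaf with its image under the stabilizer of a nearby leaf. This device is due to Benoist \cite{Benoist}; see also \cite{Bobb}.

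\begin{lemma}\label{lemma: aperiodic}
No nontrivial element of $\Gamma$ fixes $\omega_+(\iota)$ or $\omega_-(\iota)$, for any $\iota\in\MM$.
\end{lemma}

\begin{proof}
If $\gamma$ does, then one half of $\iota(\cdot,o)$ stays a bounded distance from an axis of $\gamma$, by Lemma \ref{lemma: fixed}. Replacing $\iota$ by a limit of embeddings $\gamma^{j}\iota\tau_{x}$, we may assume that its lines are parallel to the axis. In type (I) this contradicts Lemma \ref{lemma: no complete}. In the other types, by Lemma \ref{lemma: rotation}, a power of $\gamma$ preserves the image $W$ of $\iota$, and a circle acts on $T$ with no ideal fixed point. This excludes type (II).

In type (III), $G$ is transitive, so we may assume that $\gamma$ acts on $W$ as a screw motion of length $l>0$ about $\iota(\cdot,o)$. Consider an embedding $\delta\iota g$ very close to $\iota$, with $\delta\in\Gamma$, $g\in G$, and $W'=\delta W\neq W$. Say that its height $f$ is positive. The neighbor $\gamma^{-1}W'$ has height $f(x+l)$. Reversing the direction if necessary, suppose that $f(l)\leq f(0)$. Since order persists, $f(x+l)\leq f(x)$ for all $x\geq0$. So the neighbors $\gamma^{-j}W'$ converge monotonically to a $\gamma$-invariant neighbor $W''$, and $\omega_+(W'')=\omega_+(\iota)$ by Lemma \ref{lemma: fixed}.

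It follows that the angle at $\iota(jl,o)$ between $\omega_+(\iota)$ and $\omega_+(W')=\delta\omega_+(\iota)$ tends to $0$. By \eqref{eq: angle}, $\delta$ fixes $\omega_+(\iota)$. The stabilizers of $\omega_\pm(\iota)$ contain $\langle\gamma\rangle$ with finite index, so there are only finitely many such walls $W'$. Since the embeddings $\delta\iota g$ are dense in $\MM$, the point $0$ is isolated in $\HH(\iota)$, a contradiction.
\end{proof}

\subsection{Adjacent walls are asymptotic}

\begin{lemma}\label{lemma: packing}
There is $\epsilon_2>0$ with the following property. If $W'$ is adjacent to $\iota$ with $|f(0)|<\epsilon_2$, then $W'$ is a neighbor of $\iota\tau_x$ for all $x\geq0$ or for all $x\leq0$. The sum of $|f|$ over the integers of that half-line is finite.
\end{lemma}

\begin{proof}
We treat positive heights. Suppose that $\iota_1$ and $\iota_2$ are very close to some $\iota_*$ and have distinct images, and that each has an adjacent wall above it. The two pairs of walls cut out two open intervals on the normal geodesic of $\iota_*$ at $e$. \emph{These intervals are disjoint}, since otherwise the image of one $\iota_i$ would lie strictly between the walls of the other pair. By \eqref{eq: Harnack}, their lengths are comparable to the two heights.

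If the first claim fails, there are adjacent pairs $(\iota_n,W_n')$ with $f_n(0)\to0$ whose heights reach $\epsilon_1$ in both directions. Let $x_n>0$ be the first time that $f_n(x_n)=\epsilon_1$. By \eqref{eq: Harnack}, $x_n\to\infty$. After applying elements of $\Gamma$ and passing to a subsequence, $\iota_n\tau_{x_n}\to\iota_*$. The intervals above have lengths bounded below and lower ends tending to $0$. So for large $n$ the $\iota_n$ have one image $W$, and the $W_n'$ are one wall $W'$.

The lines $\iota_n(\cdot,o)$ are then parallel and within bounded distance of each other. For large $n$, the convex function $d(\cdot,W')$ tends to infinity at both ends of such a line, and hence does so uniformly on all of them. But it tends to $0$ at the points $\iota_n(e)$, which leave every compact set. This contradiction proves the first claim.

For the second, cover $\Gamma\backslash\MM$ by finitely many very small sets. The integers $j$ for which $\iota\tau_j$ lies over one of them give embeddings $\gamma_j\iota\tau_j$ very close to some $\iota_*$, with distinct $\gamma_j$. Their images are distinct, since otherwise $\gamma_j^{-1}\gamma_{j'}$ would fix $\omega_+(\iota)$. The corresponding intervals are disjoint and lie in a bounded segment, so their lengths have finite sum.
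\end{proof}

\subsection{The normal curvature}

Suppose that $\iota_n,\iota_n'\to\iota$ in $\MM$, that $\iota_n$ and $\iota_n'$ have distinct images, and let $f_n$ be the graph functions. In Lemma \ref{lemma: linearize} we have $\eta_n>0$, by Corollary \ref{cor: no crossing}, and $f_n/\eta_n\to\varphi$. Applying \eqref{eq: Harnack} to the pairs $(\iota_ng,\iota_n'g)$ gives $|d\varphi|\leq C|\varphi|$ on $G\cdot B_r$. A nonzero solution of \eqref{eq: linear} cannot vanish together with its differential, so $\varphi$ has no zero on $G\cdot B_r$. We call $\varphi/\varphi(e)=\lim f_n/f_n(e)$ a \textit{limit solution} at $\iota$. Every $\iota$ has one, because $0$ is not isolated in $\HH(\iota)$.

In particular, $\eta_n$ is comparable to the height $|f_n(e)|$. Since the fields $u_\xi$ are uniformly Lipschitz, arguing by contradiction gives a constant $C$ such that, for every neighbor $W'$ of height $h$,
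\begin{equation}\label{eq: close ends}
\text{each $\xi\in\Xi(\iota)$ has some $\xi'\in\Xi(W')$ with }\angle_{\iota(e)}(\xi,\xi')\leq C|h|.
\end{equation}

Put $k=A(\partial_x,\partial_x)\geq0$. This is a function on $N$ which depends on $\iota$.

\begin{lemma}\label{lemma: dichotomy}
One of the following holds.
\begin{itemize}
\item \emph{The flat case:} $k=0$ on $G\cdot B_r$, for all $\iota\in\MM$.
\item \emph{The curved case:} there are $L,c>0$ with $\int_0^Lk(x,o)\,dx\geq c$, for all $\iota\in\MM$.
\end{itemize}
\end{lemma}

\begin{proof}
If the second fails, compactness gives some $\iota$ with $k(\cdot,o)=0$. A limit solution $\varphi$ at $\iota$ is positive on the connected set $G\cdot B_r$, which is a union of lines, and by \eqref{eq: linear} it is locally convex there. On $\R\times\{o\}$ it is affine and positive, hence constant. A convex function which is constant on one line is constant on the nearby parallel lines. So $\varphi$ is constant on every line of $G\cdot B_r$, and $k=0$ on that set. By minimality this holds for all $\iota$.
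\end{proof}

The flat case is handled by a slow convergence argument of the kind used for flat geodesics on surfaces \cite{Wu}.

\begin{lemma}\label{lemma: flat}
In the flat case, no adjacent wall has height less than $\epsilon_2$ in absolute value, and limit solutions are constant on the lines through $B_r$.
\end{lemma}

\begin{proof}
Let $f$ be the height of such a wall, defined for $x\geq0$, say. By \eqref{eq: graph} and \eqref{eq: Harnack}, $|f''|\leq C|f|^3$, because $A$ and $A_1$ both vanish on $(\partial_x,\partial_x)$. The convex function $D$ is bounded, hence nonincreasing, so $|f|\leq C|f(x)|$ on $[x,\infty)$. Taylor's formula with step $1/|f(x)|$ now gives $|f'(x)|\leq Cf(x)^2$. Thus $1/|f|$ grows at most linearly, which contradicts Lemma \ref{lemma: packing}. On a line through $B_r$, a limit solution is affine and positive, hence constant.
\end{proof}

In the curved case, a positive nonincreasing solution of $\varphi''=k(\cdot,o)\varphi$ satisfies $-\varphi'(0)\geq\int_0^Lk\varphi\geq c\,\varphi(L)\geq c\,(\varphi(0)+L\varphi'(0))$. That is,
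\begin{equation}\label{eq: decay}
\varphi'(0)\leq-c_1\varphi(0),\qquad c_1=c/(1+cL).
\end{equation}
We will also use the classical fact that $\varphi_1\nabla\varphi_2-\varphi_2\nabla\varphi_1$ is a Killing field when $\varphi_1,\varphi_2$ solve \eqref{eq: linear} (see \cite{HPW}).

\begin{lemma}\label{lemma: curved}
In the curved case, $A=k\,dx^2$ for every $\iota\in\MM$, and every solution of \eqref{eq: linear} depends only on $x$.
\end{lemma}

\begin{proof}
Suppose first that some $\iota$ has solutions $\varphi_1,\varphi_2$ whose restrictions to $\R\times\{o\}$ are independent. Their Wronskian on this line is a constant $w\neq0$. For each $x_0$, some combination $\varphi$ vanishes at $(x_0,o)$ and has $\partial_x\varphi\neq0$ there. Its zero set is totally geodesic by \eqref{eq: linear}, hence horizontal near this point. Solving \eqref{eq: linear} along geodesics shows that $\varphi=0$ on all of $\{x_0\}\times T^\circ$. Thus $\varphi_i(x,z)=\psi(x,z)\varphi_i(x,o)$ for a single function $\psi$, and
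\[
\varphi_1\nabla\varphi_2-\varphi_2\nabla\varphi_1=w\psi^2\partial_x .
\]
This is a Killing field, so $\psi=1$, and $A=k\,dx^2$. That condition on $\iota$ is closed and invariant, so it holds on $\MM$. For any solution, the horizontal part of the gradient is then parallel along each slice, and so vanishes because $K(o)<0$.

Suppose now that no $\iota$ has two such solutions. Then all limit solutions at $\iota$ have the same derivative $\lambda(\iota)=\partial_x\varphi(e)$. Hence $f_n'(0)/f_n(0)\to\lambda(\iota)$ whenever $\iota_n\to\iota$ and $f_n$ is the height of a neighbor of $\iota_n$, with $0\neq f_n(0)\to0$. A diagonal argument shows that $\lambda$ is continuous.

The function $x\mapsto\lambda(\iota\tau_x)$ is the logarithmic derivative of a positive convex function, so it changes sign at most once. There is therefore a set $\MM_0\subset\MM$, minimal for the flow $\tau_x$, on which $\lambda$ has one sign, say $\lambda\leq0$. By \eqref{eq: decay}, $\lambda\leq-c_1$ on $\MM_0$. By compactness, neighbors of small nonzero height over points of $\MM_0$ satisfy $f'/f\leq-c_1/2$. They remain neighbors for all $x\geq0$, with height tending to $0$. By \eqref{eq: same end}, $\omega_+$ is constant near each point of $\MM_0$. A close return of such a point to itself now contradicts Lemma \ref{lemma: aperiodic}.
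\end{proof}

\subsection{Adjacent walls have the same ends}

The following is the main estimate. Adjacent walls converge along their lines, and we spread this convergence over a whole quadrant.

\begin{proposition}\label{prop: gap}
In the curved case, if $W'$ is adjacent to $\iota$ with $|f(0)|<\epsilon_2$, then $\Xi(W')=\Xi(\iota)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma: packing} we may assume that $f(x)\to0$ as $x\to+\infty$. Since $D$ is nonincreasing, every limit of $f(x_n+\cdot)/f(x_n)$ with $x_n\to\infty$ is a positive nonincreasing solution as in \eqref{eq: decay}. Hence $f(x)=O(e^{-ax})$, with $a=c_1/2$.

Let $\ell=\iota(\cdot,o)$. Let $\ell_x$ be the line of $W'$ which passes at time $x$ through the point nearest to $\ell(x)$. By \eqref{eq: same end} it stays within $D(x)$ of $\ell$ at all later times, so $d(\ell_x,\ell_{x'})\leq D(x)+D(x')$. These lines therefore converge to a line $\ell'$ of $W'$, with $d(\ell(x),\ell'(x))\leq2D(x)$.

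Fix $\xi\in\Xi(\iota)$. For each integer $j\geq0$, \eqref{eq: close ends} gives $\xi_j'\in\Xi(W')$ such that the vectors $u_\xi(\ell(j))$ and $u_{\xi_j'}(\ell'(j))$ are $O(e^{-aj})$ apart. These two fields are parallel along $\ell$ and $\ell'$ respectively. So the angle between $\xi_j'$ and $\xi_{j+1}'$, seen from any point of $\ell'$, is $O(e^{-aj})$, and $\xi_j'$ converges to some $\xi'\in\Xi(W')$.

For $t\geq0$, let $F(x,t)$ be the point at distance $t$ on the ray from $\ell(x)$ to $\xi$, and define $F'$ likewise from $\ell'$ and $\xi'$. These are flat half-planes, and $F$ lies in $\iota(N)$. At $t=0$ the vectors $\partial_tF$ and $\partial_tF'$ are $O(e^{-ax})$ apart in the unit tangent bundle. We claim that for every $\sigma\geq0$,
\begin{equation}\tag{$*_\sigma$}
d(\partial_tF,\partial_tF')=O(e^{-ax/2})\quad\text{on the sector }0\leq t\leq\sigma x,
\end{equation}
with constants depending on $\sigma$. This is true for $\sigma=0$.

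Choose $\kappa>0$ so that the time-$t$ map of the geodesic flow is $e^{\kappa t}$-Lipschitz. Assume $(*_\sigma)$ and put $\sigma'=\sigma+a/(6\kappa)$. Then $d(F,F')=O(e^{-ax/3})$ at points within any fixed distance of the sector of slope $\sigma'$. Work at such points with $x$ large, and write $F'=\exp_Fv$. In either direction $E\in\{\partial_x,\partial_t\}$, both $F$ and $F'$ trace out geodesics. So $|\nabla_Ev|$ is bounded by a constant times the maximum of $|v|$ on a unit interval, and
\[
\nabla_E\nabla_Ev+R(v,E)E=O(|v|^2+|\nabla_Ev|^2)=O(e^{-2ax/3}).
\]

Split $v=v^\top+v^\perp\nu$, with $v^\top$ tangent to the wall. This splitting is parallel. The operator $R(\cdot,\partial_x)\partial_x$ takes values in $\R\nu$, so $\nabla_x\nabla_xv^\top=O(e^{-2ax/3})$. Integrating twice from $x=+\infty$ gives
\[
v^\top=O(e^{-2ax/3}).
\]
By Lemma \ref{lemma: curved}, $A(\partial_t,\partial_t)=0$, so $R(v,\partial_t)\partial_t$ has no normal part, and $\partial_t^2v^\perp=O(e^{-2ax/3})$. Integrating twice from $t=0$ gives
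\[
v^\perp=O(x^2e^{-2ax/3}).
\]
Together these prove $(*_{\sigma'})$. The step $\sigma'-\sigma$ is constant, so the claim follows.

Thus the rays $x\mapsto F(x,\sigma x)$ and $x\mapsto F'(x,\sigma x)$ have the same endpoint for every $\sigma$. Letting $\sigma\to\infty$ gives $\xi=\xi'$. So $\Xi(\iota)\subset\Xi(W')$. These sets are both points or both circles, so they are equal.
\end{proof}

\subsection{Summing along a transversal}

\begin{proposition}\label{prop: no family}
There is no admissible family.
\end{proposition}

\begin{proof}
Put $\Lambda=\Xi$ in the curved case and $\Lambda=\{\omega_+\}$ in the flat case. Call a ray in a wall \textit{good} if it ends in $\Lambda$ of that wall, and use the same word for the corresponding rays in $N$. By Lemmas \ref{lemma: flat} and \ref{lemma: curved}, limit solutions are constant on good rays which start in $B_r$. We will show that $\Lambda$ is locally constant. In the curved case this contradicts Proposition \ref{prop: not constant}. In the flat case, applied to a close return under $\tau_x$, it contradicts Lemma \ref{lemma: aperiodic}.

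Fix $\iota$, and consider only heights $h\in\HH(\iota)$ in a small closed interval about $0$. Let $W_h$ be the neighbor of height $h$, and $p_h$ its point on the normal geodesic at $\iota(e)$. If $h$ and $h'$ are consecutive in $\HH(\iota)$, then $W_h$ and $W_{h'}$ are adjacent. By Lemma \ref{lemma: flat} this happens only in the curved case, and then $\Lambda(W_h)=\Lambda(W_{h'})$ by Proposition \ref{prop: gap}.

We claim that for each $R>0$ there is $\eta>0$ such that the following holds when $|h-h'|\leq\eta$. For each good ray $\rho$ from $p_h$ there is a good ray $\rho'$ from $p_{h'}$ with
\begin{equation}\label{eq: step}
d(\rho(R),\rho'(R))\leq2|h-h'|.
\end{equation}
If not, take counterexamples $h_n\neq h_n'$ and $\rho_n$, with $h_n$ and $h_n'$ converging to the same height. Parametrize $W_{h_n}$ and $W_{h_n'}$ by embeddings $j_n,j_n'$ with a common limit near $\iota$. Apply Lemma \ref{lemma: linearize}, and replace $j_n'$ by $j_n'\circ\exp Y_n$. Write $p_{h_n}=j_n(w_n)$ and $p_{h_n'}=j_n'(w_n')$. The points $w_n,w_n'$ tend to some $w\in B_r$, where $\varphi(w)\neq0$. The displacement from $j_n$ to $j_n'$ is asymptotically normal, so
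\[
|h_n-h_n'|^2=(1+o(1))\big(\eta_n^2\varphi(w)^2+d(w_n,w_n')^2\big).
\]
Write $\rho_n=j_n\circ\zeta_n$, and let $\zeta_n'$ be the ray in $N$ from $w_n'$ asymptotic to $\zeta_n$. On $[0,R]$, the path $j_n'\circ\zeta_n'$ is the beginning of a good ray $\rho_n'$. Since $\varphi$ is constant on $\zeta_n$,
\[
d(\rho_n(R),\rho_n'(R))\leq\eta_n|\varphi(w)|+o(\eta_n)+d(w_n,w_n')\leq(\sqrt2+o(1))\,|h_n-h_n'|.
\]
This proves the claim. The inequality \eqref{eq: step} also holds for consecutive $h,h'$, where we take $\rho'$ asymptotic to $\rho$.

Now fix $h$ and a good ray $\rho$ from $p_0$. Given $R$, we can pass from $0$ to $h$ by a finite monotone sequence in the compact set $\HH(\iota)$, in which each step has length at most $\eta$ or joins consecutive points. Summing \eqref{eq: step} gives a good ray from $p_h$ which is within $2|h|$ of $\rho$ at time $R$, and so by convexity on all of $[0,R]$. Letting $R\to\infty$, we obtain a good ray from $p_h$ asymptotic to $\rho$. Hence $\Lambda(\iota)\subset\Lambda(W_h)$. As before, the two sets are equal.
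\end{proof}

\section{Closing flats}\label{section: main}

\subsection{Main result}

\begin{theorem}[Main Result]\label{thm: main}
Let $M$ be a closed $C^\infty$ Riemannian four-manifold of nonpositive sectional curvature with universal cover $X$. Suppose that $\pi_1(M)$ does not contain $\Z^2$.
\begin{enumerate}
\item No complete totally geodesic hypersurface of $X$ splits off a line.
\item No lift of a closed geodesic of $M$ bounds a flat half-plane.
\item If $X$ contains a $2$-flat, then it contains a totally geodesic hypersurface isometric to $\R\times U$, where $U$ is an open subset of a plane of constant negative curvature.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) or (3) fails, then Proposition \ref{prop: family exists} gives an admissible family, which contradicts Proposition \ref{prop: no family}. Given (1), Lemma \ref{lemma: no complete} says that every axis has bounded cross-section, which proves (2).
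\end{proof}

Combining (3) with the flat plane and flat torus theorems gives the following.

\begin{corollary}
Let $M$ be a closed smooth four-manifold of nonpositive curvature in which no piece of totally geodesic hypersurface is locally the product of a line with a surface of constant negative curvature. Then either $\pi_1(M)$ is word hyperbolic, or $M$ contains an immersed totally geodesic flat $2$-torus.
\end{corollary}

For a real analytic metric, a hypersurface as in (3) extends to a complete one which splits off a line, and this is excluded by (1). So the corollary holds for all analytic metrics, which is the closing theorem of \cite{Schroeder4}.

\section{Further question}

We do not know whether the exception in part (3) can be removed. It enters only through Proposition \ref{prop: Killing}. If $T$ is an ideal triangle of constant curvature, say, then two crossing walls may share an open part of a slice while their triangles differ by a small isometry of the hyperbolic plane. Their ideal vertices then differ, and the proof of Corollary \ref{cor: no crossing} fails. Nearby flats in an irreducible quotient of $\mathbb H^2\times\mathbb H^2$ are displaced from one another in the same way, which suggests that the remaining case needs methods from homogeneous dynamics.

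\end{document}
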